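\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\Sone}{\mathbb S^1}

\title{Compactness of the $\bar\partial$-Neumann operator without Property $(P)$\\ in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
There is a smoothly bounded pseudoconvex domain in $\C^2$ whose $\bar\partial$-Neumann operator $N_1$ is compact and whose boundary has neither Catlin's Property $(P)$ nor McNeal's Property $(\tilde P)$. This answers in the negative the question whether compactness and Property $(P)$ are equivalent in dimension two. More generally, for all $n\ge2$ and $1\le q\le n-1$, we construct a domain in $\C^n$ with $N_q$ compact whose boundary fails $(P_q)$ and $(\tilde P_q)$ and contains a complex ball of dimension $n-2$. The case $n=3$, $q=1$ is a recent theorem of Wang, Yuan and Zhang.
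\end{abstract}

\section{Introduction}

Consider a bounded pseudoconvex domain $\Omega\subset\C^n$ with smooth boundary. For $1\le q\le n$, the complex Laplacian on $(0,q)$-forms is the self-adjoint operator attached to the quadratic form
\[
Q(U)=\|\bar\partial U\|^2+\|\bar\partial^*U\|^2,\qquad
U\in\operatorname{Dom}(\bar\partial)\cap\operatorname{Dom}(\bar\partial^*).
\]
Its bounded inverse is the $\bar\partial$-Neumann operator $N_q$; see \cite{FK72,S10} for the general theory. The operator $N_q$ is compact exactly when the set $\{U: Q(U)+\|U\|^2\le1\}$ is precompact in $L^2$. By density, it is enough to test this on forms smooth up to the boundary. Compactness of $N_q$ implies that $N_q$ preserves Sobolev spaces \cite{KN65} and that $N_{q+1}$ is compact \cite[\S2.1]{S06}.

The main sufficient conditions for compactness come from potential theory. Write $\mathcal L_\lambda(t)=\sum\lambda_{z_j\bar z_k}t_j\bar t_k$ for the complex Hessian. We follow the formulation in \cite{S06}. The boundary has Catlin's Property $(P_q)$ if, for each $M>0$, there are a neighborhood $V$ of $b\Omega$ and a function $\lambda\in C^2(V\cap\Omega)$ with $0\le\lambda\le1$ such that the sum of any $q$ eigenvalues of $\mathcal L_\lambda$ is at least $M$. In McNeal's Property $(\tilde P_q)$, the bound on $\lambda$ gives way to the condition $|\partial\lambda(t)|^2\le C\mathcal L_\lambda(t)$, with $C$ independent of $M$. Either property makes $N_q$ compact \cite{C84,M02}. The versions in which $\lambda$ is defined on both sides of $b\Omega$ imply these, so they fail whenever these do.

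Whether the conditions are also necessary is an old problem. They are necessary on convex domains, by work of Fu and Straube \cite{FS98}. In $\C^2$ there has been further evidence for necessity. There an analytic disc in the boundary destroys compactness as well as $(P_1)$ \cite{FS01}, and so do the subtler sets studied by Matheos \cite{M98}. Christ and Fu \cite{CF05} took up the question whether compactness is equivalent to $(P_1)$ for all smoothly bounded pseudoconvex domains in $\C^2$, and proved that it is for Hartogs domains. They also showed, by means of the Aharonov--Bohm effect, that a boundary version of the equivalence fails for a nonsmooth Hartogs domain. Straube \cite{S04} found a geometric criterion for compactness in $\C^2$, but noted in \cite{S06} that he knew no domain satisfying it and violating $(\tilde P_1)$.

In higher dimensions, \c{S}ahuto\u{g}lu and Straube \cite{SS06} and Dall'Ara \cite{D18} proved that complex manifolds in the boundary obstruct compactness under nondegeneracy hypotheses. In particular, if $N_1$ is compact then $b\Omega$ contains no complex manifold of dimension $n-1$ \cite{SS06}. Recently Wang, Yuan and Zhang \cite{WYZ26} found a complete Reinhardt domain in $\C^3$ with $N_1$ compact and an analytic disc in the boundary. Thus $(P_1)$ and $(\tilde P_1)$ are not necessary in $\C^3$. In their example it is the disc that defeats these properties, so the method cannot reach $\C^2$.

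The aim of this paper is to settle the necessity question in every dimension and every form degree, and above all in $\C^2$. Only $q\le n-1$ is at issue, because a smooth boundary always has $(P_n)$, as large multiples of the square of a defining function show. Our examples also contain complex manifolds of dimension $n-2$ in their boundaries, which is the largest dimension compatible with compactness of $N_1$.

The domain in $\C^2$ is fibered by round discs, but it has no rotational symmetry built in. Its boundary is a circle bundle with an $SU(1,1)$ connection, flat over a Swiss cheese $K\subset\C$ and positively curved over the holes. The holes are so small that $(\tilde P_1)$ fails. Compactness is produced by the holonomy around them. This use of holonomy over a Swiss cheese, together with Kato's inequality, comes from the nonsmooth example in \cite{CF05}. On a smooth Hartogs domain the holonomies commute, and the pigeonhole principle produces frequencies at which they have almost no effect. The new ingredient here is the use of commutators. Two holes of masses $s$ and $t$ give a commutator of size $st$, so $3b$ holes control $b^2$ dyadic ranges of frequency. This gain leaves room for a $C^\infty$ boundary. The idea that M\"obius maps near the identity can move all functions of high frequency was suggested by the spectral gap theorem of Bourgain and Yehudayoff \cite{BY13}, which we do not use. For earlier uses of disc bundles and disc-fibered domains, see \cite{DO85,BR86}.

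A thickening of this domain handles $q=n-1$ in $\C^n$. For $q\le n-2$ we use the mechanism discovered in \cite{WYZ26}: a potential whose Hessian exceeds its radial derivative by an unbounded factor. We realize it by a closed formula in every dimension and deduce compactness directly from the Cauchy--Pompeiu formula. Together the constructions give the following result.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $1\le q\le n-1$. There is a bounded pseudoconvex domain $\Omega\subset\C^n$ with $C^\infty$ boundary such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $N_q$ is compact on $\Omega$;
\item $b\Omega$ contains an affine complex ball of dimension $n-2$;
\item $b\Omega$ has neither Property $(P_q)$ nor Property $(\tilde P_q)$.
\end{enumerate}
In particular, compactness of $N_1$ implies neither $(P_1)$ nor $(\tilde P_1)$ for smoothly bounded pseudoconvex domains in $\C^2$. For $n\ge3$, a single complete Reinhardt domain serves for all $q\le n-2$.
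\end{theorem}

\section{The construction of the domains}

We construct domains $\Omega_n$ ($n\ge2$) for the case $q=n-1$, and Reinhardt domains $\Omega_n^\sharp$ ($n\ge3$) for the case $q\le n-2$. Let $\D\subset\C$ be the unit disc, $D=\{z\in\C:|z|<2\}$, and $\B$ the unit ball of $\C^{n-2}$. Fix a smooth convex function $\vartheta$ on $\mathbb R$ with $\vartheta=0$ on $(-\infty,1]$, $\vartheta'>0$ on $(1,\infty)$ and $\vartheta(16)=1$. Fix also $\beta\in C^\infty(\C)$, positive on $\D$ and zero elsewhere, with integral $1$.

Set
\[
\nu_k=k!,\qquad b_k=\nu_k^5,\qquad r_k=2^{-\nu_k^8},\qquad T_k=\nu_k^9,\qquad
d_k=\frac1{(6b_k+1)\nu_{k+1}}.
\]
Choose $k_0\ge2$ so large that, for all $k\ge k_0$,
\begin{equation}\label{eq:k0}
2r_k<d_k,\qquad 2T_{k+1}\le b_k^2,\qquad
3r_k^{-2}\sup\beta\le2^{T_k/2},\qquad
\sum_{j\ge k_0}3\pi\nu_j^7r_j<1.
\end{equation}
A \emph{$k$-square} is an open square of the grid $\nu_k^{-1}\mathbb Z^2$. These grids are nested.

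We define the \emph{holes of generation $k$} by induction on $k\ge k_0$. Call a $k$-square $R$ \emph{admissible} if $R\subset\D$ and $R$ meets no hole of an earlier generation. For each admissible $R$, let $R'$ be its lower left $(k+1)$-square. Cut the horizontal side of $R'$ into $6b_k+1$ intervals of length $d_k$. Call the first, third, fifth, and so on, the \emph{gaps} $I_0,\dots,I_{3b_k}$. Over the midpoint of each of the other $3b_k$ intervals, place an open disc of radius $r_k$ centered on the horizontal midline of $R'$. These discs are the holes of generation $k$. There are at most $3\pi\nu_k^7$ of them, and all holes of all generations are pairwise disjoint.

Each hole $H$ receives a \emph{mass} $m_H>0$ and a \emph{type} $e_H$. The type is one of the positive functions
\[
e_0(\theta)=1,\qquad e_1(\theta)=2+\cos\theta,\qquad e_2(\theta)=2+\sin\theta
\]
on $\Sone$. To the $3b_k$ holes in each $R'$ we assign, in any order, the pairs
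\begin{equation}\label{eq:masses}
(m_H,e_H)=(2^{-T_k-jb_k},e_0),\quad(2^{-T_k-j},e_1),\quad(2^{-T_k-j},e_2),
\qquad0\le j<b_k.
\end{equation}
If $H$ has center $c$ and radius $r$, let $\beta_H(z)=r^{-2}\beta((z-c)/r)$. Put
\[
F_k(z,\theta)=\sum_{H\text{ of generation }k}m_H\beta_H(z)e_H(\theta),\qquad
F=\sum_{k\ge k_0}F_k,\qquad
K=\overline\D\setminus\bigcup_HH.
\]

\begin{lemma}\label{lem:cheese}
The function $F$ and the compact set $K$ have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $F$ is smooth on $\C\times\Sone$, positive over the holes and zero elsewhere. Moreover $\sum_{j\ge k}F_j\le2^{-T_k/2}$ for $k\ge k_0$.
\item Almost every point of $K$ lies in an admissible $k$-square for all large $k$.
\item There is $\Lambda<\infty$ such that the first Dirichlet eigenvalue of every bounded open neighborhood of $K$ is at most $\Lambda$.
\end{enumerate}
\end{lemma}

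\begin{proof}
(a) The holes are disjoint, so $\|F_k\|_{C^p}\le C_p2^{-\nu_k^9+(p+2)\nu_k^8}$. This is summable in $k$ for every $p$. The last assertion follows from disjointness and the third condition in \eqref{eq:k0}.

(b) The squares $R'$ of generation $j$ have total area at most $\pi(j+1)^{-2}$. By the Borel--Cantelli lemma, for almost every $z\in K$ there is $j_0$ such that $z$ lies in no $R'$ of generation $j\ge j_0$. We may also assume that $z\in\D$, and that $z$ is on no grid line and on the boundary of no hole. Let $R$ be the $k$-square containing $z$. A square $R'$ of generation $j$ with $j_0\le j<k$ is a $(j+1)$-square not containing $z$, so it is disjoint from $R$. The holes of generation less than $j_0$ are finite in number and lie at positive distance from $z$. Hence $R$ is admissible when $k$ is large.

(c) For a hole $H$ with center $c$ and radius $r_k$, let $f_H$ be the continuous function that equals $1$ on $H$, vanishes for $|z-c|\ge\sqrt{r_k}$, and is harmonic in between. Its Dirichlet integral is $4\pi/(\nu_k^8\log2)$. Therefore
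\[
\sum_H\int|df_H|^2\le C\sum_k\nu_k^{-1}<\infty,
\]
and $\sup_Hf_H$ belongs to the Sobolev space $W^1(\C)$. By the last condition in \eqref{eq:k0}, the supports of the $f_H$ have total area less than $\pi$. So
\[
f=(1-|z|^2)_+\bigl(1-\sup_Hf_H\bigr)
\]
is a nonzero element of $W^1(\C)$ that vanishes off $K$. Its mollifications converge to it in $W^1$ and are eventually supported in any given neighborhood of $K$. Take $\Lambda=\int|df|^2/\int f^2$.
\end{proof}

Let $G=SU(1,1)$. It acts on $\Sone$ by M\"obius maps, and we write $g\cdot\omega$ for the M\"obius action of any invertible matrix $g$. Let $\mathfrak t$ be the three-dimensional space of real trigonometric polynomials of degree at most one. We identify it with the Lie algebra of $G$ by
\[
\xi(\theta)=c_0+2\operatorname{Im}(c_1e^{-i\theta})
\quad\longleftrightarrow\quad
\hat\xi=\begin{pmatrix}ic_0/2&c_1\\ \bar c_1&-ic_0/2\end{pmatrix}.
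\]
For $\omega=e^{i\theta}$, the derivative of $\exp(t\hat\xi)\cdot\omega$ at $t=0$ is $c_1+ic_0\omega-\bar c_1\omega^2=i\omega\,\xi(\theta)$. Thus $\exp(t\hat\xi)$ is the flow of $\xi\partial_\theta$.

For $z=x+iy$ with $|z|<4$, define $\varphi=-\frac12\log(1-\vartheta(|z|^2))$ and
\[
a_0(z)=\varphi_x(z)+\int_0^x\varphi_{yy}(x'+iy)\,dx',\qquad
a(z,\theta)=a_0(z)+\kappa\int_0^xF(x'+iy,\theta)\,dx'.
\]
Here $\kappa\in(0,1)$ is a small parameter. Then $a(z,\cdot)\in\mathfrak t$, and $a_0=0$ on $\D$. The function
\[
a_x=\Delta\varphi+\kappa F
\]
vanishes for $z\in K$ and is positive for $z\notin K$. We shall realize
\[
X=\partial_x,\qquad Y=\partial_y-a\,\partial_\theta,\qquad L=\tfrac12(X-iY)
\]
as complex tangential vector fields on the boundary of a domain. Note that
\begin{equation}\label{eq:bracket}
[L,\bar L]=-\tfrac i2\,a_x\,\partial_\theta.
\end{equation}

\begin{proposition}\label{prop:Omega2}
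For all sufficiently small $\kappa$ there is a bounded pseudoconvex domain $\Omega_2\subset\C^2$ with smooth boundary such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $t\overline{\Omega_2}\subset\Omega_2$ for $0\le t<1$;
\item there is a diffeomorphism $(z,\theta)\mapsto(z,w(z,\theta))$ of $D\times\Sone$ onto $b\Omega_2\cap\{|z|<2\}$ under which $L$ has type $(1,0)$;
\item the weakly pseudoconvex boundary points are exactly those with $z\in K$.
\end{enumerate}
\end{proposition}

\begin{proof}
We look for $w$ in the form $g(z)\cdot e^{i\theta}$, with $g(z)\in GL(2,\C)$. The expression $g\cdot e^{i\theta}$ is holomorphic in the entries of $g$, and $(X+iY)w$ is its derivative in the direction $2g_{\bar z}-ig\hat a$. Hence $\bar Lw=0$ provided that
\begin{equation}\label{eq:g}
2g_{\bar z}=ig\hat a.
\end{equation}
Let $\alpha=-\varphi+i\int_0^x\varphi_y(x'+iy)\,dx'$. Then $2\alpha_{\bar z}=-a_0$, so $g_0=\operatorname{diag}(e^{\alpha/2},e^{-\alpha/2})$ solves \eqref{eq:g} with $a_0$ in place of $a$.

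Choose $\chi_1\in C_c^\infty(\{|z|<4\})$ equal to $1$ for $|z|\le3$, and set
\[
E=\tfrac i2\chi_1\,g_0(\hat a-\hat a_0)g_0^{-1}.
\]
This is $\kappa$ times a fixed smooth matrix function with compact support. The operator $h\mapsto(hE)*\frac1{\pi z}$ has norm $O(\kappa)$ on $C^2(\{|z|\le4\})$, since derivatives can be put on $hE$. A Neumann series therefore gives a solution of $h=I+(hE)*\frac1{\pi z}$ with $h=I+O(\kappa)$ in $C^2$. As $h_{\bar z}=hE$, elliptic regularity shows that $h$ is smooth. The invertible matrix $g=hg_0$ solves \eqref{eq:g} for $|z|\le3$.

Define $(p_1,p_2)^{\mathsf T}=g(z)^{-1}(w,1)^{\mathsf T}$ and
\[
\rho_0=|w|^2+\vartheta(|z|^2)-1,\qquad
\rho_1=e^{-\varphi}\bigl(|p_1|^2-|p_2|^2\bigr),\qquad
\rho=\rho_0+\chi_2(z)(\rho_1-\rho_0),
\]
where $\chi_2\in C_c^\infty(\{|z|<3\})$ is real and equals $1$ on $\overline D$. Let $\Omega_2=\{\rho<0\}$. If $h$ is replaced by $I$, then $\rho_1$ becomes $\rho_0$. Thus $\rho-\rho_0$ is a combination of $1,w,\bar w,|w|^2$ whose coefficients are supported in $|z|<3$ and are $O(\kappa)$ in $C^2$. For small $\kappa$, the set $\{\rho\le0\}$ therefore lies in the bidisc $\{|z|\le4,\ |w|\le2\}$, on which $\rho-\rho_0=O(\kappa)$ in $C^2$.

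The function $\rho_0$ is convex and $\rho_0(0)=-1$, so its derivative along the radial (Euler) field is at least $\rho_0+1$. Hence, for small $\kappa$, we have $\rho(0)<0$ and the radial derivative of $\rho$ is positive on $\{\rho=0\}$. This shows that $\Omega_2$ is a smoothly bounded domain satisfying (a). Over $D$ its boundary is $\{|p_1|=|p_2|\}$, which is parametrized by $w=g(z)\cdot e^{i\theta}$. Since $\bar Lz=\bar Lw=0$, we obtain (b).

The function $\rho_0$ is strictly plurisubharmonic for $|z|>1$. So, for small $\kappa$, the boundary points with $|z|\ge2$ are strictly pseudoconvex. Over $D$, by \eqref{eq:bracket}, the Levi form is
\[
\mathcal L_\rho(L)=\partial\rho([L,\bar L])=\tfrac12a_x\cdot(-i\rho_ww_\theta).
\]
The factor $-i\rho_ww_\theta$ is real because $\partial_\theta$ is tangent to the boundary. It equals $e^{-2\varphi}+O(\kappa)$, so it is positive. This proves pseudoconvexity and (c).
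\end{proof}

By the theorem of Diederich and Forn\ae ss \cite{DF77}, there are a smooth defining function $r$ for $\Omega_2$ and a positive integer $m$ such that $-(-r)^{1/m}$ is strictly plurisubharmonic on $\Omega_2$. For $n\ge3$, let
\[
\Omega_n=\{(z,w,\zeta)\in\Omega_2\times\C^{n-2}:\ r(z,w)+\vartheta(|\zeta|^2)^m<0\}.
\]

\begin{proposition}\label{prop:Omegan}
$\Omega_n$ is a smoothly bounded pseudoconvex domain. The part of $b\Omega_n$ where $|\zeta|\le1$ is $b\Omega_2\times\overline\B$, and the rest is strictly pseudoconvex.
\end{proposition}

\begin{proof}
The fibers over $\Omega_2$ are balls centered at $0$ with bounded radii, so $\Omega_n$ is bounded and connected. At a boundary point with $|\zeta|\le1$ we have $r=0$ and $dr\ne0$. At a boundary point with $|\zeta|>1$ we have $r<0$, and the $\zeta$-gradient of $\vartheta(|\zeta|^2)^m$ is nonzero. So the boundary is smooth. Finally, $\Omega_n$ is the subset of $\Omega_2\times\C^{n-2}$ where the plurisubharmonic function $-(-r)^{1/m}+\vartheta(|\zeta|^2)$ is negative. Near a boundary point with $|\zeta|>1$, this is a strictly plurisubharmonic defining function.
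\end{proof}

We turn to the Reinhardt domains. For $n\ge3$, use coordinates $(\zeta,w,u)\in\C^{n-2}\times\D\times\C$. Put
\[
\Phi(\zeta,w)=\exp\bigl(-e^{-2|\zeta|^2}(\log|w|^2)^2\bigr),\qquad\Phi(\zeta,0)=0,
\]
and
\[
\Omega_n^\sharp=\{\rho^\sharp<0\},\qquad
\rho^\sharp=|u|^2+\vartheta(|\zeta|^2)+3\Phi(\zeta,w)-1.
\]

\begin{proposition}\label{prop:Reinhardt}
$\Omega_n^\sharp$ is a smoothly bounded pseudoconvex complete Reinhardt domain. On its closure $|w|^2<1/e$. At boundary points with $w\ne0$ we have $w\rho^\sharp_w>0$ and
\begin{equation}\label{eq:ratio}
\mathcal L_{\rho^\sharp}(t)\ge\frac13\Bigl(\log\frac1{|w|^2}\Bigr)\,w\rho^\sharp_w\,|t|^2,
\qquad t\in\C^n.
\end{equation}
\end{proposition}

\begin{proof}
As $w\to0$, each derivative of $\Phi$ is bounded by $\Phi$ times a power of $1/|w|$, and $\Phi$ decays faster than every power of $|w|$. Both bounds are locally uniform in $\zeta$. So $\Phi$ is smooth, and flat along $w=0$.

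For $w\ne0$ write $s=\log(1/|w|^2)$, $p=|\zeta|^2-\log s$ and $\Theta(p)=\exp(-e^{-2p})$. Then $\Phi=\Theta(p)$. Where $\rho^\sharp\le0$, the quantity $A=e^{-2p}=s^2e^{-2|\zeta|^2}$ is at least $\log3>1$. Hence $s>1$ there, and
\[
0<\Theta'(p)=2Ae^{-A}<1,\qquad\Theta''(p)=4A(A-1)e^{-A}>0.
\]
The complex Hessian of $p$ in $(\zeta,w)$ is diagonal, with entries $1,\dots,1$ and $e^s/s^2>1$. Also $wp_w=1/s$. It follows that $\mathcal L_{\rho^\sharp}(t)\ge\Theta'(p)|t|^2$ and $w\rho^\sharp_w=3\Theta'(p)/s$, which proves \eqref{eq:ratio}. Where $w=0$, flatness of $\Phi$ gives $\mathcal L_{\rho^\sharp}\ge0$.

The set $\{\rho^\sharp\le0\}$ is compact, and $\rho^\sharp$ is a nondecreasing function of the modulus of each coordinate. Its gradient is nonzero at boundary points with $w\ne0$ or $u\ne0$. At the remaining boundary points $\vartheta(|\zeta|^2)=1$, so the $\zeta$-gradient is nonzero.
\end{proof}

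\begin{proposition}\label{prop:failure}
The boundaries of $\Omega_n$ and $\Omega_n^\sharp$ contain affine complex balls of dimension $n-2$. Properties $(P_q)$ and $(\tilde P_q)$ fail for $\Omega_n$ when $q=n-1$, and for $\Omega_n^\sharp$ when $q\le n-2$.
\end{proposition}

\begin{proof}
The balls are $\{p\}\times\B$ with $p\in b\Omega_2$, and $\B\times\{0\}\times\{1\}$.

Suppose that a domain $\Omega$ has $(P_q)$ or $(\tilde P_q)$. Then for every $M$ there are a neighborhood $V$ of $b\Omega$ and a positive function $\psi\in C^2(V\cap\Omega)$ such that
\begin{equation}\label{eq:super}
\sum_{j=1}^q\mathcal L_\psi(t^{(j)})\le-M\psi
\qquad\text{for all orthonormal }t^{(1)},\dots,t^{(q)}.
\end{equation}
Indeed, take $\psi=2-\lambda$ in the first case and $\psi=e^{-\lambda/(2C)}$ in the second, where $\lambda$ corresponds to a large enough constant. In the second case $\mathcal L_\psi\le-\psi\mathcal L_\lambda/(4C)$. We show that $M$ must be bounded.

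First let $\Omega=\Omega_n$ and $q=n-1$; when $n=2$, omit $\zeta$ throughout. Compose $\psi$ with a dilation of ratio slightly less than $1$ and halve $M$. By Proposition~\ref{prop:Omega2}(a), we may then assume that \eqref{eq:super} holds in a full neighborhood of $b\Omega_2\times\overline\B$.

Write $L=\partial_z+\ell\,\partial_w$, so that $|L|^2=1+|\ell|^2\ge1$. Over $K$, the bracket $[L,\bar L]=(L\bar\ell)\partial_{\bar w}-(\bar L\ell)\partial_w$ vanishes by \eqref{eq:bracket}. Hence, over $K$,
\[
\mathcal L_\psi(L)=L\bar L\psi-(L\bar\ell)\psi_{\bar w}=\tfrac14(X^2+Y^2)\psi.
\]
Let $\mathcal P=|L|^{-2}(X^2+Y^2)+\Delta_\zeta$. Applying \eqref{eq:super} to $L/|L|$ and the vectors $\partial_{\zeta_j}$ gives $\mathcal P\psi\le-4M\psi$ on $K\times\Sone\times\overline\B$. By continuity, $\mathcal P\psi\le-M\psi$ on $V_0\times\Sone\times\overline\B$ for some smoothly bounded open set $V_0$ with $K\subset V_0\Subset D$.

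Let $f_1(z)$ and $f_2(\zeta)$ be nonnegative first Dirichlet eigenfunctions of $V_0$ and $\B$. The eigenvalue of $f_1$ is at most $\Lambda$, by Lemma~\ref{lem:cheese}(c). Call the eigenvalue of $f_2$ $\Lambda'$; if $n=2$, take $f_2=1$ and $\Lambda'=0$. Normalize $f=f_1f_2$ so that the maximum of $f/\psi$ on $\overline{V_0}\times\Sone\times\overline\B$ is $1$. The maximum is attained at an interior point, where $\psi-f$ has a local minimum equal to $0$. Since $f$ does not depend on $\theta$, at that point
\[
-M\psi\ge\mathcal P\psi\ge\mathcal Pf\ge-(\Lambda+\Lambda')f=-(\Lambda+\Lambda')\psi.
\]
Thus $M\le\Lambda+\Lambda'$.

Now let $\Omega=\Omega_n^\sharp$ and $q\le n-2$. For small $\varepsilon>0$, the closed ball $\overline\B\times\{0\}\times\{1-\varepsilon\}$ lies in $V\cap\Omega$. On a $q$-dimensional linear section of this ball, \eqref{eq:super} says that $\Delta\psi\le-4M\psi$. The same comparison bounds $4M$ by the first Dirichlet eigenvalue of the unit ball of $\C^q$.
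\end{proof}

\section{Compactness of the $\bar\partial$-Neumann operator $N_q$}

\subsection{Estimates near the weakly pseudoconvex set}

Let $\mathcal H=L^2(\Sone)$. Up to the end of Lemma~\ref{lem:high}, $\|\cdot\|$ denotes its norm. The group $G$ acts unitarily on $\mathcal H$ by
\[
\pi(g)v=|(g^{-1})'|^{1/2}\,v\circ g^{-1}.
\]
For $\xi\in\mathfrak t$, the generator of $\pi(\exp t\hat\xi)$ is $-D_\xi$, where $D_\xi=\xi\partial_\theta+\frac12\xi'$ is skew-symmetric. For $\tau\ge2$, let $\mathcal H_\tau$ be the span of the functions $e^{ij\theta}$ with $\tau/2\le|j|\le2\tau$. We write $|\xi|$ for the supremum norm on $\mathfrak t$, and $|\cdot|$ also for the norm of a matrix. Then
\begin{equation}\label{eq:Bernstein}
\|D_\xi v\|\le C|\xi|\tau\|v\|,\qquad
\|D_\xi^2v\|\le C|\xi|^2\tau^2\|v\|,\qquad v\in\mathcal H_\tau.
\end{equation}

\begin{lemma}\label{lem:commutator}
There are absolute constants $C>0$ and $\eta,\mu\in(0,1)$, with $\mu$ a power of $2$, for which the following holds. Let $0<s,t\le\eta$ and $\tau\ge8$ satisfy $st\tau=\mu$. Let $\gamma_0,\gamma_1,\gamma_2\in G$ satisfy
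\[
|\gamma_0-I-s\hat e_0|\le\eta s,\qquad
|\gamma_j-I-t\hat e_j|\le\eta t\quad(j=1,2).
\]
Then
\[
\|v\|\le C\sum_{j=0}^2\|\pi(\gamma_j)v-v\|,\qquad v\in\mathcal H_\tau.
\]
\end{lemma}

\begin{proof}
For $j=1,2$, the commutator $\Gamma_j=\gamma_0\gamma_j\gamma_0^{-1}\gamma_j^{-1}$ satisfies
\[
\Gamma_j-I=[\gamma_0-I,\gamma_j-I]\,\gamma_0^{-1}\gamma_j^{-1}
=st\bigl([\hat e_0,\hat e_j]+O(\eta)\bigr).
\]
The matrices $[\hat e_0,\hat e_1]$ and $[\hat e_0,\hat e_2]$ correspond to $\sin\theta$ and $-\cos\theta$. For small $\eta$ we can therefore write $\Gamma_j=\exp\hat\xi_j$, where
\[
\xi_1=st(\sin\theta+O(\eta)),\qquad\xi_2=st(-\cos\theta+O(\eta))
\]
and the errors lie in $\mathfrak t$. We have $\|v'\sin\theta\|+\|v'\cos\theta\|\ge\|v'\|\ge\frac\tau2\|v\|$. So \eqref{eq:Bernstein} gives
\[
\|D_{\xi_1}v\|+\|D_{\xi_2}v\|
\ge st\Bigl(\frac\tau2-1-C\eta\tau\Bigr)\|v\|\ge\frac\mu4\|v\|,
\]
once $\eta$ is small enough. Taylor's formula and unitarity give
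\[
\|\pi(\Gamma_j)v-v+D_{\xi_j}v\|\le\tfrac12\|D_{\xi_j}^2v\|\le C\mu^2\|v\|,
\]
with $C$ independent of $\mu$. For small $\mu$ we conclude that $\sum_{j=1}^2\|\pi(\Gamma_j)v-v\|\ge\frac\mu8\|v\|$. Finally, by unitarity again,
\[
\|\pi(\Gamma_j)v-v\|\le2\|\pi(\gamma_0)v-v\|+2\|\pi(\gamma_j)v-v\|.\qedhere
\]
\end{proof}

We view a function $v(z,\theta)$ as an $\mathcal H$-valued function of $z$ and set
\[
\nabla v=(\partial_xv,\ \partial_yv-D_av)=(Xv,\ Yv-\tfrac12a_\theta v).
\]
The ordinary gradient in $z$ is denoted by $d$. Since $D_a$ is skew-symmetric, Kato's inequality
\begin{equation}\label{eq:Kato}
\bigl|d\|v\|\bigr|\le\|\nabla v\|
\end{equation}
holds almost everywhere. The next lemma is the main estimate.

\begin{lemma}\label{lem:square}
Let $\kappa$ be a sufficiently small power of $2$. There is a constant $C$ with the following property. Suppose that $k\ge k_0$, that $l$ is an integer with $2T_k\le l<2T_{k+1}$, and that $\tau=\mu\kappa^{-2}2^l$. Then
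\[
\int_R\|v\|^2\le C\Bigl(\frac{\log\nu_k}{\nu_k}\Bigr)^2\int_R\bigl(\|\nabla v\|^2+\|v\|^2\bigr)
\]
for every admissible $k$-square $R$ and every smooth $v:\overline R\to\mathcal H_\tau$.
\end{lemma}

\begin{proof}
\emph{Step 1: removal of the late generations.} On $\D$ put
\[
A=\kappa\int_0^x\sum_{j\le k+1}F_j\,dx',\qquad
\widetilde\nabla v=(\partial_xv,\ \partial_yv-D_Av).
\]
By Lemma~\ref{lem:cheese}(a), $|A|\le\kappa$ and $|a-A|\le2^{-T_{k+2}/2}\le2^{-l}$ on $\D$. Hence \eqref{eq:Bernstein} gives $\|\nabla v-\widetilde\nabla v\|\le C\kappa^{-2}\|v\|$. So it suffices to prove
\begin{equation}\label{eq:goal}
\int_R\|v\|^2\le C\Bigl(\frac{\log\nu_k}{\nu_k}\Bigr)^2\mathcal I,
\qquad\text{where }\mathcal I=\int_R\|\widetilde\nabla v\|^2.
\end{equation}
Since $R$ is admissible, $R'$ meets no hole of generation less than $k$. The $(k+1)$-square $R'$ contains holes of generation $k$, so it is not admissible and meets no hole of generation $k+1$. Therefore $A_x=\kappa F_k$ on $R'$.

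\emph{Step 2: holonomy.} Let $y_-<y_0<y_+$ be the heights of the bottom, the midline and the top of $R'$. Define $P:\overline{R'}\to G$ by
\[
\partial_yP=-\hat AP,\qquad P(x,y_-)=I,
\]
and let $S(x)=P(x,y_+)$. Then $P=I+O(\kappa)$. Here and below the implied constants are absolute. Differentiation gives $\partial_y(P^{-1}P_x)=-P^{-1}\hat A_xP$, so that
\begin{equation}\label{eq:Px}
(P^{-1}P_x)(x,y)=-\kappa\int_{y_-}^y(P^{-1}\hat F_kP)(x,y')\,dy'.
\end{equation}
In particular, $S$ has a constant value $S_j$ on each gap $I_j$.

Let $H$ be the hole of generation $k$ between $I_{j-1}$ and $I_j$. Between these gaps, \eqref{eq:Px} gives
\[
S^{-1}S'=-\kappa m_H\Bigl(\int\beta_H\,dy\Bigr)\bigl(\hat e_H+O(\kappa)\bigr).
\]
Multiply on the left by $S_{j-1}^{-1}S=I+O(\kappa)$ and integrate in $x$. Since $\beta_H\ge0$ has integral $1$, the result is $S_{j-1}^{-1}S_j=I-\kappa m_H(\hat e_H+O(\kappa))$. Inverting and conjugating, we find for $z\in R'$ that
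\begin{equation}\label{eq:holonomy}
\gamma_H(z):=P(z)S_j^{-1}S_{j-1}P(z)^{-1}=I+\kappa m_H\bigl(\hat e_H+O(\kappa)\bigr).
\end{equation}

\emph{Step 3: almost invariance.} Consider the rectangles
\[
R^-=R'\cap\{y<y_0-d_k/2\},\qquad R^+=R'\cap\{y>y_0+d_k/2\},
\]
and the squares $\Sigma_j=I_j\times(y_0-d_k/2,\,y_0+d_k/2)$ that join them. Set
\[
v^-=\pi(P)^{-1}v,\qquad v^+=\pi(PS^{-1})^{-1}v=\pi(S)v^-.
\]
Both $P$ and $PS^{-1}$ solve the equation $\partial_yZ=-\hat AZ$. By \eqref{eq:Px}, $P_x=0$ on $R^-$ and on each $\Sigma_j$. Likewise
\[
(PS^{-1})_x=P\,(P^{-1}P_x-S^{-1}S')\,S^{-1}
\]
vanishes on $R^+$ and on each $\Sigma_j$. It follows that
\begin{equation}\label{eq:flat}
\|dv^\pm\|=\|\widetilde\nabla v\|\qquad\text{on }R^\pm\cup\bigcup_j\Sigma_j.
\end{equation}

Let $\bar v^\pm\in\mathcal H$ be the mean of $v^\pm$ over $R^\pm$. We compare it with the mean over $\Sigma_j$. Suppose that two rectangles of bounded eccentricity are nested and have comparable areas. By the Poincar\'e inequality in the plane, the means of a function over them differ by at most a constant times the $L^2$ norm of its gradient on the larger one. The constant does not depend on the scale, and the same bound holds for $\mathcal H$-valued functions.

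Pass from $\Sigma_j$ to the rectangle formed by $\Sigma_j$ and the congruent square just below it, and then to that lower square. From there, pass through increasing subrectangles of $R^-$, whose sides at most double at each step, to $R^-$ itself. This takes $O(\log b_k)=O(\log\nu_k)$ steps. By \eqref{eq:flat}, the mean of $v^-$ over $\Sigma_j$ is within $C(\log\nu_k)\mathcal I^{1/2}$ of $\bar v^-$. The same holds for $v^+$ and $\bar v^+$. Since $v^+=\pi(S_j)v^-$ on $\Sigma_j$, we obtain
\[
\|\pi(S_j)\bar v^--\bar v^+\|\le C(\log\nu_k)\mathcal I^{1/2}
\qquad\text{for every }j.
\]
Consequently, for $z\in R^-$ and $H$ as in Step 2,
\begin{equation}\label{eq:invariance}
\begin{aligned}
\|\pi(\gamma_H(z))v(z)-v(z)\|
&=\|\pi(S_{j-1})v^-(z)-\pi(S_j)v^-(z)\|\\
&\le2\|v^-(z)-\bar v^-\|+C(\log\nu_k)\mathcal I^{1/2}.
\end{aligned}
\end{equation}

\emph{Step 4: choice of three holes.} By \eqref{eq:k0}, $0\le l-2T_k<b_k^2$. So $l=2T_k+jb_k+j'$ with $0\le j,j'<b_k$. By \eqref{eq:masses}, the square $R'$ contains a hole of type $e_0$ and mass $2^{-T_k-jb_k}$. It also contains holes of types $e_1$ and $e_2$ and mass $2^{-T_k-j'}$. Put
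\[
s=\kappa2^{-T_k-jb_k},\qquad t=\kappa2^{-T_k-j'},\qquad\text{so that }st\tau=\mu.
\]
If $\kappa$ is below an absolute constant, then \eqref{eq:holonomy} shows that the three elements $\gamma_H(z)$ satisfy the hypotheses of Lemma~\ref{lem:commutator}. Apply that lemma to $v(z)\in\mathcal H_\tau$ and use \eqref{eq:invariance}. Then square, integrate over $R^-$, and use the Poincar\'e inequality with \eqref{eq:flat}. This gives
\[
\int_{R^-}\|v\|^2\le C\nu_{k+1}^{-2}(\log\nu_k)^2\,\mathcal I.
\]

\emph{Step 5: from $R^-$ to $R$.} Let $f=\|v\|$, and let $f_R$ be its mean over $R$. Inequality \eqref{eq:Kato} holds for $\widetilde\nabla$ as well, so $\int_R|f-f_R|^2\le C\nu_k^{-2}\mathcal I$. Moreover
\[
|R^-|f_R^2\le2\int_{R^-}f^2+2\int_R|f-f_R|^2,\qquad|R|\le C(k+1)^2|R^-|.
\]
Together these give $\int_Rf^2\le C\nu_k^{-2}\bigl((\log\nu_k)^2+k^2\bigr)\mathcal I$. As $k\le C\log\nu_k$, this proves \eqref{eq:goal}.
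\end{proof}

From now on $\kappa$ is a fixed power of $2$, small enough for Proposition~\ref{prop:Omega2} and Lemma~\ref{lem:square}.

For a smoothly bounded domain $\Omega$, let $T^cb\Omega$ be the complex tangent bundle of the boundary. Let $\mathcal S(b\Omega)\subset L^2(b\Omega)$ be the completion of $C^\infty(b\Omega)$ in the norm
\[
\|f\|_{\mathcal S}^2=\int_{b\Omega}\Bigl(|f|^2+\bigl|df|_{T^cb\Omega}\bigr|^2\Bigr).
\]
At a strictly pseudoconvex point, the sections of $T^cb\Omega$ and their brackets span the tangent space. So H\"ormander's subelliptic estimate \cite{H67} and Rellich's lemma give the following fact.
\begin{equation}\label{eq:Hormander}
\text{Bounded subsets of $\mathcal S(b\Omega)$ are precompact in $L^2_{\rm loc}$ of the strictly pseudoconvex set.}
\end{equation}
By Proposition~\ref{prop:Omega2}(b), $X$ and $Y$ span $T^cb\Omega_2$ over $D$, and the parametrization is smooth up to $|z|=2$. For $v\in C_c^\infty(D\times\Sone)$, the quantity $\|v\|_{\mathcal S}^2$ is therefore comparable to
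\[
\mathcal E(v)=\int_D\bigl(\|\nabla v\|^2+\|v\|^2\bigr).
\]

\begin{lemma}\label{lem:high}
There are numbers $\varepsilon_j\to0$ such that $\int_D\|v\|^2\le\varepsilon_j\mathcal E(v)$ for all $j\ge1$ and all $v\in C_c^\infty(D;\mathcal H_{2^j})$.
\end{lemma}

\begin{proof}
Suppose not. Then there are powers of two $\tau_p\to\infty$ and functions $v_p\in C_c^\infty(D;\mathcal H_{\tau_p})$ with $\int_D\|v_p\|^2=1$ and $\mathcal E(v_p)\le C$. By \eqref{eq:Kato}, the scalar functions $f_p=\|v_p\|$ are bounded in $W^1_0(D)$. After passing to a subsequence, $f_p\to f$ in $L^2(D)$, and $\int_Df^2=1$.

Since $\tau_p\to\infty$, the $v_p$ tend weakly to $0$ in $L^2(D\times\Sone)$. By \eqref{eq:Hormander} and Proposition~\ref{prop:Omega2}(c), they tend to $0$ in $L^2_{\rm loc}((D\setminus K)\times\Sone)$. So $f=0$ almost everywhere on $D\setminus K$.

For large $p$, we can write $\tau_p=\mu\kappa^{-2}2^l$ with $2T_{k_p}\le l<2T_{k_p+1}$, and $k_p\to\infty$. Let $G_p$ be the union of the admissible $k_p$-squares. Summing Lemma~\ref{lem:square} over these squares gives $\int_{G_p}f_p^2\to0$, and hence $\int_{G_p}f^2\to0$. By Lemma~\ref{lem:cheese}(b) and Fatou's lemma, $f=0$ almost everywhere on $K$. This contradicts $\int_Df^2=1$.
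\end{proof}

The estimate needed on $\Omega_n^\sharp$ is simpler. Let $B=\{(\zeta,u):|u|^2+\vartheta(|\zeta|^2)<1\}$. The slice of $\Omega_n^\sharp$ over $(\zeta,u)\in B$ is a disc $\{|w|<\sigma(\zeta,u)\}$. The radius $\sigma$ is continuous and tends to $0$ at $bB$.

\begin{lemma}\label{lem:weight}
Every $(0,1)$-form $U\in\operatorname{Dom}(\bar\partial^*)$ that is smooth on the closure of $\Omega_n^\sharp$ satisfies
\[
\int_{\Omega_n^\sharp}\Bigl(\log\frac1{\sigma^2}\Bigr)|U|^2\le CQ(U).
\]
\end{lemma}

\begin{proof}
On the unit disc, the Cauchy integral is bounded from $L^2(b\D)$ to $L^2(\D)$, and convolution with $1/w$ is bounded on $L^2(\D)$. The Cauchy--Pompeiu formula and scaling therefore give
\[
\int_{|w|<\sigma}|f|^2\le C\sigma\int_{|w|=\sigma}|f|^2\,|dw|+C\sigma^2\int_{|w|<\sigma}|f_{\bar w}|^2.
\]
Apply this on each slice to the coefficients $U_j$, multiply by $\log(1/\sigma^2)$, and integrate over $B$. Let $dS$ be surface measure. On the part of the boundary where $w\ne0$, the coarea formula gives
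\[
\sigma\,|dw|\,dV(\zeta,u)=2w\rho^\sharp_w\,\frac{dS}{|d\rho^\sharp|}.
\]
Using \eqref{eq:ratio} and $\sigma^2\log(1/\sigma^2)\le1$, we obtain
\[
\int_{\Omega_n^\sharp}\Bigl(\log\frac1{\sigma^2}\Bigr)|U|^2
\le C\int_{b\Omega_n^\sharp}\mathcal L_{\rho^\sharp}(U_1,\dots,U_n)\,\frac{dS}{|d\rho^\sharp|}
+C\sum_j\int_{\Omega_n^\sharp}\Bigl|\frac{\partial U_j}{\partial\bar w}\Bigr|^2.
\]
By the Morrey--Kohn identity, $Q(U)$ equals the boundary integral on the right plus the sum of the squared norms of all antiholomorphic first derivatives of the $U_j$. The lemma follows.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:embedding}
For every $n\ge2$, the inclusion $\mathcal S(b\Omega_n)\subset L^2(b\Omega_n)$ is compact.
\end{proposition}

\begin{proof}
Let $n=2$. By \eqref{eq:Hormander} and a cutoff in $z$, it suffices to show that the functions $v\in C_c^\infty(D\times\Sone)$ with $\mathcal E(v)\le1$ form a precompact subset of $L^2$.

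Choose smooth functions $p_j:\mathbb R\to[0,1]$, $j\ge0$, with $\sum_jp_j^2=1$ and $|p_j'|\le C2^{-j}$. We take $p_0$ supported in $[-2,2]$, and $p_j$ supported in $\{2^{j-1}\le|t|\le2^{j+1}\}$ for $j\ge1$. Let $\Pi_j$ be the Fourier multiplier $e^{il\theta}\mapsto p_j(l)e^{il\theta}$.

Because $a(z,\cdot)\in\mathfrak t$, the matrix of $D_a$ in the basis $e^{il\theta}$ is tridiagonal. Its entries in column $l$ are $O(1+|l|)$, uniformly for $z\in D$. We also have
\[
\sup_l\,(1+|l|)^2\sum_j|p_j(l\pm1)-p_j(l)|^2<\infty.
\]
Hence $\sum_j\|[D_a,\Pi_j]v\|_{\mathcal H}^2\le C\|v\|_{\mathcal H}^2$, and so $\sum_j\mathcal E(\Pi_jv)\le C\mathcal E(v)$. By Lemma~\ref{lem:high},
\[
\Bigl\|v-\sum_{j\le J}\Pi_j^2v\Bigr\|_{L^2}^2
\le\sum_{j>J}\|\Pi_jv\|_{L^2}^2\le C\sup_{j>J}\varepsilon_j,
\]
which tends to $0$ as $J\to\infty$, uniformly in $v$. For fixed $j$, the operator $\partial_\theta$ is bounded on the range of $\Pi_j$. So the functions $\Pi_jv$, and with them $\Pi_j^2v$, are bounded in $W^1_0(D\times\Sone)$. Rellich's lemma now gives the claim for $n=2$.

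Let $n\ge3$, and let $\mathcal F$ be a bounded subset of $\mathcal S(b\Omega_n)$. By \eqref{eq:Hormander} and Proposition~\ref{prop:Omegan}, $\mathcal F$ is precompact in $L^2(b\Omega_n\cap\{|\zeta|\ge1+\delta\})$ for each $\delta>0$.

On $b\Omega_2\times\B$, the complex tangent bundle is $T^cb\Omega_2\oplus\C^{n-2}$. Hence $\mathcal F$ is bounded in both $L^2(\B;\mathcal S(b\Omega_2))$ and $W^1(\B;L^2(b\Omega_2))$. By the case $n=2$, for each $\varepsilon>0$ there is an orthogonal projection $\Pi$ of finite rank in $L^2(b\Omega_2)$ such that $\|f-\Pi f\|_{L^2}\le\varepsilon\|f\|_{\mathcal S}$ on $\mathcal S(b\Omega_2)$. Rellich's lemma on $\B$ shows that $\Pi\mathcal F$ is precompact. So $\mathcal F$ is precompact in $L^2(b\Omega_2\times\B)$.

It remains to exclude concentration along the compact hypersurface $b\Omega_2\times b\B$ of $b\Omega_n$. Along it, the radial field in $\zeta$ lies in $T^cb\Omega_n$ and is transverse to the hypersurface. Extend this field to a smooth section of $T^cb\Omega_n$. The one-dimensional Sobolev inequality along its integral curves gives, for small $\delta$,
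\[
\int_{b\Omega_n\cap\{1\le|\zeta|\le1+\delta\}}|f|^2\le C\delta\|f\|_{\mathcal S}^2.
\]
Therefore $\mathcal F$ is precompact in $L^2(b\Omega_n)$.
\end{proof}

The next lemma passes from the boundary to the interior. For $n=2$ it is due to Matheos \cite{M98}; see \cite[\S2.1]{CF05}. It rests on maximal estimates of the kind studied by Derridj \cite{De78}. We include a proof for all $n$.

\begin{lemma}\label{lem:transfer}
Let $\Omega\subset\C^n$, $n\ge2$, be a smoothly bounded pseudoconvex domain. If the inclusion $\mathcal S(b\Omega)\subset L^2(b\Omega)$ is compact, then $N_{n-1}$ is compact.
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth defining function, and write $\partial_j=\partial/\partial z_j$ and $\rho_j=\partial_j\rho$. Consider the forms
\[
U=\sum_{j=1}^n(-1)^{j-1}U_j\,d\bar z_1\wedge\dots\wedge d\bar z_{j-1}\wedge d\bar z_{j+1}\wedge\dots\wedge d\bar z_n
\]
in $\operatorname{Dom}(\bar\partial^*)$ that are smooth on $\overline\Omega$ and satisfy $Q(U)+\|U\|^2\le1$. In this proof, ``bounded'' means uniformly bounded over these forms, in $L^2(\Omega)$ unless another space is named.

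By the Morrey--Kohn identity, all the derivatives $\partial U_j/\partial\bar z_k$ are bounded. The differences $\partial_kU_j-\partial_jU_k$ are bounded too, since up to sign they are the coefficients of $\bar\partial^*U$. The boundary condition says that $U_{jk}=\rho_kU_j-\rho_jU_k$ vanishes on $b\Omega$. A smooth function $f$ vanishing on $b\Omega$ satisfies $\|df\|^2=4\sum_k\|\partial f/\partial\bar z_k\|^2$. So the functions $U_{jk}$ and $\rho U_l$ are bounded in $W^1(\Omega)$.

For $L_{jk}=\rho_k\partial_j-\rho_j\partial_k$ we have, pointwise,
\[
L_{jk}U_l=\rho_k\partial_lU_j-\rho_j\partial_lU_k+O(|\bar\partial^*U|)
=\partial_lU_{jk}+O(|\bar\partial^*U|+|U|).
\]
Thus $L_{jk}U_l$, $\bar L_{jk}U_l$ and $\rho\,dU_l$ are all bounded. Let $Z$ be any smooth vector field whose boundary values lie in $T^cb\Omega$. Then $Z$ is a smooth combination of the $L_{jk}$ and $\bar L_{jk}$, plus $\rho$ times a smooth field. Hence $ZU_l$ is bounded.

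Identify a thin collar of the boundary with $b\Omega\times[0,\delta]$, with second coordinate $t$. Take finitely many vector fields spanning $T^cb\Omega$ and extend them independently of $t$. The preceding bound shows that $U_l$ is bounded in $L^2((0,\delta);\mathcal S(b\Omega))$. The field $\sum_j\rho_j\,\partial/\partial\bar z_j$ has a nonvanishing $\partial_t$-component on the collar. So $\partial_tU_l$ is the sum of a term bounded in $L^2$ and a derivative of $U_l$ along $b\Omega$. It is therefore bounded in $L^2((0,\delta);W^{-1}(b\Omega))$.

We now use the Aubin--Lions lemma \cite{A63}. Let $E_0\subset E_1\subset E_2$ be continuous inclusions of Hilbert spaces, the first one compact. The lemma says that a family bounded in $L^2((0,\delta);E_0)$, with derivatives bounded in $L^2((0,\delta);E_2)$, is precompact in $L^2((0,\delta);E_1)$. Hence the $U_l$ are precompact in $L^2$ of the collar. Off the collar they are precompact by Rellich's lemma, because $\rho U_l$ is bounded in $W^1$. So $N_{n-1}$ is compact.
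\end{proof}

\begin{proposition}\label{prop:compact}
For $n\ge2$, the operator $N_{n-1}$ is compact on $\Omega_n$. For $n\ge3$, all the operators $N_q$, $q\ge1$, are compact on $\Omega_n^\sharp$.
\end{proposition}

\begin{proof}
The first statement follows from Proposition~\ref{prop:embedding} and Lemma~\ref{lem:transfer}.

For the second, it suffices to treat $q=1$. Consider the smooth $(0,1)$-forms in $\operatorname{Dom}(\bar\partial^*)$ with $Q(U)+\|U\|^2\le1$. By Lemma~\ref{lem:weight}, their squared $L^2$ norms on $\{\sigma<\delta\}$ are at most $C/\log(1/\delta)$. The closure of $\Omega_n^\sharp\cap\{\sigma\ge\delta\}$ meets the boundary only where $|w|\ge\delta$, and these points are strictly pseudoconvex by \eqref{eq:ratio}. Kohn's local subelliptic estimate \cite{FK72} and interior ellipticity therefore make the forms precompact in $L^2(\Omega_n^\sharp\cap\{\sigma\ge\delta\})$. Letting $\delta\to0$ shows that they are precompact in $L^2(\Omega_n^\sharp)$.
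\end{proof}

Theorem~\ref{thm:main} now follows from Propositions~\ref{prop:failure} and~\ref{prop:compact}, with $\Omega=\Omega_n$ for $q=n-1$ and $\Omega=\Omega_n^\sharp$ for $q\le n-2$.

\begin{thebibliography}{WYZ26}
\bibitem[M98]{M98} P. Matheos, \emph{A Hartogs domain with no analytic discs in the boundary for which the $\bar\partial$-Neumann problem is not compact}, Ph.D. thesis, UCLA, 1998.
\end{thebibliography}

\end{document}
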